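# The Lefschetz genus of a finitely presented group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s(\Gamma)$ be the least genus of a closed oriented surface whose fundamental group surjects onto a finitely presented group $\Gamma$. We show that the least genus of a Lefschetz fibration with fundamental group $\Gamma$ lies between $s(\Gamma)$ and $s(\Gamma)+2$, and that the constant $2$ is optimal for fibrations with a section. The least genus of a Lefschetz pencil is at most $s(\Gamma)+4$. The same method gives Lefschetz fibrations with non-primitive fiber class, and shows that the isomorphism problem for Lefschetz fibrations of any fixed genus at least $5$ is undecidable.

## 1. Introduction

All Lefschetz fibrations are over $S^2$ and relatively minimal, unless stated otherwise. A fibration or pencil is *nontrivial* if it has a critical point. We write $\Sigma_g^b$ for the compact oriented surface of genus $g$ with $b$ boundary components.

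By Gompf [Go] and Donaldson [Do], every finitely presented group $\Gamma$ is the fundamental group of a symplectic 4-manifold carrying a Lefschetz pencil. Korkmaz [Kor] defined $g(\Gamma)$ to be the least genus of a Lefschetz fibration that has a section and has fundamental group $\Gamma$. Kobayashi and Monden [KM] defined $g_P(\Gamma)$ in the same way for pencils, and asked for its value.

The known general upper bounds depend on the relators. Suppose $\Gamma$ has $n$ generators and $k$ relators, with total syllable length $\ell$ and maximal syllable length $l$. Following the first construction in [ABKP], it was shown that
$$g(\Gamma)\le 2(n+\ell-k)\ \ \text{[Kor]},\qquad g(\Gamma)\le 2n+l-1\ \ \text{[Kob]},\qquad g_P(\Gamma)\le 4(n+l-1)+k\ \ \text{[KM]}.$$
The recent construction [AC] has genus $3n$, but needs a presentation in which each generator occurs at most once in each relator.

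Define
$$s(\Gamma)=\min\{h : \pi_1\Sigma_h \text{ surjects onto } \Gamma\}.$$
If $d$ is the least number of generators of $\Gamma$, then $d/2\le s(\Gamma)\le d$. A fiber carries the fundamental group, so $s(\Gamma)$ is a lower bound for both genera. We show that it is the right answer up to a bounded error.

**Theorem A.** *For every finitely presented group $\Gamma$,*
$$s(\Gamma)\le g(\Gamma)\le s(\Gamma)+2,\qquad\qquad g(\Gamma)\le g_P(\Gamma)\le s(\Gamma)+4 .$$
*More precisely, let $h\ge \max\{s(\Gamma),1\}$. Then $\Gamma$ is the fundamental group of a nontrivial Lefschetz fibration of genus $h+2$ with a section, and of a nontrivial Lefschetz pencil of genus $h+4$. In both cases all vanishing cycles are nonseparating.*

For example, every finitely presented two-generator group occurs for a fibration of genus $4$ and for a pencil of genus $6$.

Theorem A also settles a question on Betti numbers. A nontrivial holomorphic genus-$g$ fibration over $\mathbb{CP}^1$ has $b_1\le g+1$ [Xi]. Baykur constructed symplectic pencils with $b_1=g+1$ and asked whether this is the maximum [Ba, Question 20]. It is not. Taking $\Gamma=\pi_1\Sigma_h$ gives nontrivial fibrations with $b_1=2g-4$ and nontrivial pencils with $b_1=2g-8$. The general upper bound is $2g-2$ (see [Kn]).

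**Theorem B.** *Let $h\ge2$ and $\pi=\pi_1\Sigma_h$. Let $\Gamma=\pi/R$ be finitely presented, where $1\ne R\subset[\pi,[\pi,\pi]]$. Then $s(\Gamma)=h$ and $g(\Gamma)=h+2$.*

Since $g(\pi_1\Sigma_h)=h$ and $g(\mathbb Z)=2$ [Kor], the values taken by $g-s$ are exactly $0$, $1$ and $2$. We do not know whether the constant $4$ for pencils can be lowered to $3$ or $2$.

The method answers two further questions. Baykur and Hamada [BH] recently found the first Lefschetz fibrations without sections, in genera $7$ and $9$. Their examples have primitive fiber class. They left open whether the fiber class is always primitive, and asked whether a multisection of degree $2$ always exists [BH, Question 21]. Counterexamples were known for achiral fibrations, by work of Gompf discussed there.

**Theorem C.** *Let $g\ge 2$ and $m\geq 1$. There is a genus-$g$ Lefschetz fibration $X\to S^2$ whose fiber class has divisibility $m$ in $H_2(X;\mathbb Z)/\mathrm{torsion}$ if and only if $m$ divides $g-1$. In that case $X$ can be taken simply connected.*

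The degree of any multisection of such a fibration is divisible by $m$. So there is a genus-$3$ fibration with no section, and a genus-$4$ fibration with no multisection of degree $2$.

Auroux's problem list [Au2] asks whether Hurwitz equivalence of positive Dehn twist factorizations is decidable. Liberman and Teicher [LT] proved undecidability for braid factorizations with unrestricted factors.

**Theorem D.** *Fix $g\ge5$. No algorithm decides whether two positive factorizations of $1\in\mathrm{Mod}(\Sigma_g)$ are Hurwitz equivalent, whether they define isomorphic fibrations, or whether their total spaces are diffeomorphic. For fixed $g\ge7$, the same holds for pencils of genus $g$ with one base point.*

**Method and credit.** We partially order mapping classes using only Dehn twists about curves that die in $\Gamma$. The main point is that two handles that die in $\Gamma$ already force a positive relation, however large the rest of the surface is.

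Several ingredients have precedents. Lemma 3.3 is a form of the commutator trick behind arbitrarily long positive factorizations [BKM, DKP, BMV]. Maps exchanging two subsurfaces were used in [BV], and Lemma 3.2 is modelled on Smith's pencils on torus bundles [Sm3]. The braid relation of a branched cover also appears in [BH]. Twisted fiber sums are used as in [Kor]. Section 7 adapts the idea of Mihailova's subgroups of a product of two free groups.

## 2. Preliminaries

Let $\Sigma=\Sigma_g^b$ with $b\ge1$. Mapping classes fix the boundary pointwise and compose as functions. We write $t_c$ for the right-handed twist about $c$, and ${}^f x=fxf^{-1}$. For a subsurface $Y$, we also write $\mathrm{Mod}(Y)$ for its image in $\mathrm{Mod}(\Sigma)$. The product of the boundary twists of $\Sigma$ is a central element $\tau$. We use the standard relations and the change of coordinates principle from [FM]. In particular, $t_at_b(a)=b$ if $a$ and $b$ meet once.

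Let $N$ be a normal subgroup of $\pi_1\Sigma$ containing the boundary curves. A word $t_{v_1}\cdots t_{v_n}$ *presents* $N$ if the $v_i$ and the boundary curves normally generate $N$.

Suppose that such a word has product $\tau^M$ and that the $v_i$ are nonseparating. It then defines a genus-$g$ Lefschetz fibration with $b$ sections of square $-M$ and with fundamental group $\pi_1\Sigma/N$. If $M=1$, blowing down the sections gives a symplectic Lefschetz pencil with the same fundamental group [GS].

### The order

Call a loop *null* if it lies in $N$, and call a connected subsurface *null* if all its loops are. Let $G_N\subset\mathrm{Mod}(\Sigma)$ be the stabilizer of $N$. A twist about a null curve acts trivially on $\pi_1\Sigma/N$, so it lies in $G_N$.

Let $P_N$ be the monoid generated by right-handed twists about nonseparating null curves. For $x,y\in G_N$, write
$$x\succeq y\quad\text{if}\quad xy^{-1}\in P_N .$$
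The monoid $P_N$ is invariant under conjugation by $G_N$. Hence $\succeq$ is transitive and invariant under left and right multiplication, and inequalities can be multiplied. We use three consequences.

**(O1)** Deleting factors that are $\succeq1$ from a product gives a smaller element.

**(O2)** If $f\succeq1$, then $f\succeq {}^fy\cdot y^{-1}$ for every $y\in G_N$.

Indeed, ${}^fy\cdot y^{-1}=f\cdot yf^{-1}y^{-1}$, and $yf^{-1}y^{-1}\preceq1$.

**(O3)** Let $T$ be a null one-holed torus containing curves $a,b$ that meet once. Every $y\in\mathrm{Mod}(T)$ satisfies $y\preceq(t_at_b)^k$ for some $k\geq 0$.

Indeed, $y$ is a word in $t_a^{\pm1}$ and $t_b^{\pm1}$, and each letter is $\preceq t_at_b$.

### Slides

Let $a$ be a nonseparating curve, viewed as the meridian of a tube attached along two feet. Dragging one foot around a loop $r$ that avoids the other foot gives a diffeomorphism, called a *slide* along $r$. The loop $r$ need not be simple. The slide is well defined up to powers of $t_a$.

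A slide fixes $a$ and all curves disjoint from $a\cup r$. It inserts $r^{\pm1}$ into a loop wherever that loop runs over the tube, and it inserts a conjugate of $a^{\pm1}$ wherever the loop crosses $r$. In particular, it lies in $G_N$ if $a$ and $r$ are null.

## 3. Exchanging two tori

Let $V\cong\Sigma_2^2$ be a regular neighborhood of a chain of curves $c_1,\dots,c_5$, and write $t_i=t_{c_i}$. Let $T$ and $T'$ be one-holed tori that are neighborhoods of $c_1\cup c_2$ and $c_4\cup c_5$. Put
$$\Delta=(t_1t_2t_3t_4t_5)(t_1t_2t_3t_4)(t_1t_2t_3)(t_1t_2)\,t_1 .$$
Collapsing $T$ and $T'$ to points turns $V$ into an annulus with two marked points.

**Lemma 3.1.** *The class $\Delta$ has a representative that exchanges $T$ and $T'$. In suitable coordinates, the induced map of the marked annulus is the rotation by $\pi$ away from the boundary, joined to the identity by a right-handed half twist in each of the two boundary collars.*

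*Proof.* Realize $V$ as $\{w^2=(z^2-1)(z^2-4)(z^2-9),\ |z|\le5\}$, with the $c_i$ lying over the intervals between consecutive branch points. Then $\Delta$ is the lift of the Garside half twist of the $z$-disk. That map is $z\mapsto-z$ outside a boundary collar, and a right-handed half twist in the collar.

Near the two components of $\partial V$, the coordinate $w$ is an odd function of $z$. So, away from the collars, the lift that fixes $\partial V$ is $(z,w)\mapsto(-z,-w)$. This is a free orientation-preserving involution. It preserves each boundary circle, and it exchanges $T$ and $T'$ if they are chosen symmetrically. The induced involution of the annulus is therefore the deck transformation of the connected double cover of an annulus, which is the rotation by $\pi$. ∎

Now let $p:\Sigma_h\to S^2$ be a simple branched cover of degree $n$ with $r$ branch values. Mark the $n$ points over a regular value. Remove small disks around $b\ge1$ of the ramification points, and replace small disks around the marked points by one-holed tori $T_1,\dots,T_n$. The result is $\Sigma\cong\Sigma_{h+n}^b$.

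Let $N_0$ be the normal closure of the boundary curves and the groups $\pi_1T_j$. Then $\pi_1\Sigma/N_0=\pi_1\Sigma_h$. Let $L$ be the product of the commuting subgroups $\mathrm{Mod}(T_j)$.

**Lemma 3.2.** *In $\mathrm{Mod}(\Sigma)$ there is a relation*
$$\tau=\Delta_1\Delta_2\cdots\Delta_r\,x,\qquad x\in L. \tag{1}$$
*Here $\Delta_i$ is a copy of $\Delta$ in a subsurface $V_i\cong V$ that is null for $N_0$. The two tori of $V_i$ are the $T_j$ exchanged by the monodromy of $p$ at the $i$-th branch value, and $V_i$ is disjoint from the other $T_j$. If a disk was removed at the $i$-th ramification point, its boundary is a component of $\partial V_i$.*

*Proof.* We may assume $b=r$, since unwanted boundary components can be capped afterwards. Call the boundary curves $\delta_1,\dots,\delta_r$.

For $z$ outside small disks around the branch values, $p^{-1}(z)$ is a set of $n$ points in the interior of $\Sigma_h^r$. By isotopy extension, a loop of such values $z$ gives a mapping class of $\Sigma_h^r$ that preserves the marked set. A standard system of positive loops around the branch values gives classes $\beta_i$ with $\beta_1\cdots\beta_r=1$.

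Near a ramification point, $p$ has the form $w\mapsto w^2$. As $z$ travels once counterclockwise around the branch value, the two points $\pm\sqrt z$ make a counterclockwise half turn around the hole. The other points move in small disjoint disks.

Thus, after transport along the tail of the loop, $\beta_i$ is supported in an annulus $A_i$ that is adjacent to $\delta_i$ and contains exactly two marked points. It is the rotation by $\pi$, with a right-handed half twist in the outer collar and a left-handed half twist in the collar of $\delta_i$.

Let $V_i$ be $A_i$ with the two tori inserted. It is null. By Lemma 3.1, a copy $\Delta_i$ of $\Delta$ in $V_i$ induces $\beta_it_{\delta_i}$. So $\Delta_1\cdots\Delta_r$ and $\tau$ both preserve $\bigcup T_j$, and they induce the same mapping class of the marked surface. They therefore differ by a class supported in $\bigcup T_j$. ∎

**Lemma 3.3.** *If $V\subset\Sigma$ is null, then $\Delta^{28}\succeq y$ for every $y\in\mathrm{Mod}(T)\,\mathrm{Mod}(T')$.*

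*Proof.* Let $d$ and $e$ be the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$. Each meets $c_4$ once, so each is nonseparating. The chain relation and (O1) give
$$t_dt_e=(t_1t_2t_3)^4\succeq t_1t_2t_3^2 .$$
Since $t_d,t_e,t_3$ commute, for every $k\ge0$ we obtain
$$(t_1t_2)^k\preceq (t_d^kt_3^{-k})(t_e^kt_3^{-k}).$$

The element $f=t_4t_dt_3t_4\succeq1$ sends $c_3$ to $d$. By (O2), $t_d^kt_3^{-k}\preceq f$. By (O1), we have $t_i\preceq\Delta$ and $t_d\preceq(t_1t_2t_3)^4\preceq\Delta^4$, so $f\preceq\Delta^7$. The same argument applies to $e$. Hence $(t_1t_2)^k\preceq\Delta^{14}$ for all $k\geq 0$.

By (O3), every element of $\mathrm{Mod}(T)$ is $\preceq\Delta^{14}$. Conjugating by $\Delta$ gives the same bound for $\mathrm{Mod}(T')$. Multiply the two inequalities. ∎

## 4. Proof of Theorem A

### Fibrations

**Proposition 4.1.** *Let $\Sigma=\Sigma_g^b$ with $g\ge3$ and $1\le b\le3$. Suppose that $\Sigma$ contains two disjoint one-holed tori $T_1,T_2$ that are null for $N$.*

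1. *For every $y\in\mathrm{Mod}(T_1)\,\mathrm{Mod}(T_2)$ we have $\tau^{28}\succeq y$.*
2. *If $\pi_1\Sigma/N$ is finitely presented, then some $\tau^M$ with $M\ge1$ is the product of a positive word in nonseparating twists that presents $N$.*

*Proof.* Put $h=g-2$. By change of coordinates, $(\Sigma,T_1,T_2)$ arises from the construction of Section 3 for a double cover $\Sigma_h\to S^2$, which has $2h+2\ge b$ branch values. We have $N_0\subset N$, so it suffices to prove part 1 for the order defined by $N_0$.

Relation (1) gives $\tau\succeq\Delta_1x$. Since $\Delta_1$ normalizes $L$,
$$\tau^{28}\succeq(\Delta_1x)^{28}=\Delta_1^{28}x'\qquad\text{for some }x'\in L.$$
Lemma 3.3 gives $\Delta_1^{28}\succeq yx'^{-1}$, which proves part 1.

For part 2, let $a_j,b_j\subset T_j$ be curves meeting once. Apply part 1 for $N_0$ to $y=t_{a_1}t_{b_1}t_{a_2}t_{b_2}$. This writes $\tau^{28}$ as a positive word $W_0$ whose curves lie in $N_0$ and include $a_1,b_1,a_2,b_2$. So $W_0$ presents $N_0$.

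The group $N/N_0\subset\pi_1\Sigma_h$ is the normal closure of finitely many elements $r_1,\dots,r_k$. Regard $T_1$ as a tube with meridian $a_1$. Let $\phi_j$ slide one of its feet along a loop that represents $r_j$ and avoids $T_2$. Then $\phi_j$ fixes $a_1,a_2,b_2$ and the boundary. The image of $\phi_j(b_1)$ in $\pi_1\Sigma_h$ is conjugate to $r_j^{\pm1}$.

Therefore $N_0,\phi_1(N_0),\dots,\phi_k(N_0)$ generate $N$. The word
$$W_0\cdot{}^{\phi_1}W_0\cdots{}^{\phi_k}W_0$$
presents $N$, and its product is $\tau^{28(k+1)}$. ∎

### Pencils

A pencil requires the first power of the boundary twist. With two more handles, that first power contains all powers of the boundary twist of a suitable subsurface.

**Proposition 4.2.** *Let $h\ge1$, and let $\Sigma=\Sigma_{h+4}^1$ have boundary $\delta$. There are disjoint one-holed tori $T_1,\dots,T_4$ and a subsurface $Z\cong\Sigma_{h+2}^3$ containing $T_3$ and $T_4$ with the following properties. Let $N_0$ be the normal closure of $\delta$ and the four groups $\pi_1T_j$, and let $\tau_Z$ be the product of the boundary twists of $Z$.*

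1. *Inclusion induces an isomorphism $\pi_1Z/\langle\!\langle\partial Z,\pi_1T_3,\pi_1T_4\rangle\!\rangle\to\pi_1\Sigma/N_0=\pi_1\Sigma_h$.*
2. *For every $M\ge0$ there is a positive word $U_M$ in nonseparating twists that presents $N_0$ and satisfies $t_\delta=U_M\,\tau_Z^M$.*

*Proof.* Consider the transpositions
$$(13),\ (24),\ (12),\ (13),\ (24),\ (34),$$
followed by $2h$ copies of $(12)$. They generate $S_4$ and have trivial product. So they define a simple $4$-fold branched cover of $S^2$, which has genus $h$ by the Riemann–Hurwitz formula.

Apply Lemma 3.2 with one hole, placed at the third ramification point. We use the order defined by $N_0$.

The subsurface $V_3$ contains $T_1$ and $T_2$, and has $\delta$ as a boundary component. Let $c_1,\dots,c_5$ be its chain, numbered so that $c_1,c_2\subset T_1$ and $c_4,c_5\subset T_2$. (Reversing the chain does not change the element $\Delta_3$.)

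The curves $c_1,c_3,c_5$ cut $V_3$ into two four-holed spheres, each containing one component of $\partial V_3$. Let $Z$ be the complement in $\Sigma$ of the one that contains $\delta$. Then $Z\cong\Sigma_{h+2}^3$ and $\tau_Z=t_1t_3t_5$. Property 1 holds because both quotients are the fundamental group of the surface obtained by collapsing $V_3$, $T_3$ and $T_4$ to points.

Fix $m\ge28$. Since $t_2t_3(c_2)=c_3$, (O1) and (O2) give
$$\Delta_3\succeq t_2t_3\succeq t_3^mt_2^{-m}.$$
For any $y\in\mathrm{Mod}(T_3)$ and $y'\in\mathrm{Mod}(T_4)$, (O2) also gives
$$\Delta_4\succeq{}^{\Delta_4}y\cdot y^{-1},\qquad \Delta_5\succeq{}^{\Delta_5}y'\cdot y'^{-1}.$$

Write the element $x$ in (1) as $x_1x_2x_3x_4$ with $x_j\in\mathrm{Mod}(T_j)$. The map $\Delta_4$ carries $T_3$ to $T_1$, and $\Delta_5$ carries $T_4$ to $T_2$. So we can choose $y$ and $y'$ such that
$${}^{\Delta_4}y=t_2^mt_1^mx_1^{-1},\qquad {}^{\Delta_5}y'=t_5^mx_2^{-1}.$$
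Delete $\Delta_6,\dots,\Delta_r$ from (1) and substitute these three inequalities. The four groups $\mathrm{Mod}(T_j)$ commute, so
$$t_\delta\succeq\Delta_1\Delta_2\;t_3^m\,t_1^m\,t_5^m\;z=\Delta_1\Delta_2\,\tau_Z^m\,z,\qquad z=y^{-1}x_3\,y'^{-1}x_4 .$$

The element $z$ depends on $m$, but it lies in $\mathrm{Mod}(T_3)\,\mathrm{Mod}(T_4)$. Proposition 4.1(1), applied in $Z$, gives $\tau_Z^{28}\succeq z^{-1}$. This remains true in $\Sigma$, because nonseparating null curves of $Z$ are nonseparating and null in $\Sigma$. Hence
$$t_\delta\succeq\Delta_1\Delta_2\,\tau_Z^{m-28}.$$

Take $m=M+28$. Then $t_\delta=w\,\Delta_1\Delta_2\,\tau_Z^M$ for a positive word $w$ in nonseparating null curves. The curves of $\Delta_1\Delta_2$ include a pair of generators for each of the four tori. So $U_M=w\Delta_1\Delta_2$ presents $N_0$. ∎

*Proof of Theorem A.* The fundamental group of a fiber surjects onto that of the total space, so $s\le g$. Blowing up the base points of a pencil, and then blowing down any exceptional spheres in fibers, gives a fibration with a section. So $g\le g_P$.

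Let $h\ge\max\{s(\Gamma),1\}$ and choose a surjection $\pi_1\Sigma_h\to\Gamma$. Apply Proposition 4.1(2) to the kernel of $\pi_1\Sigma_{h+2}^3\to\pi_1\Sigma_h\to\Gamma$. The resulting word $W$, with product $\tau^M$, defines the required fibration.

Regard $W$ as a word in the subsurface $Z$ of Proposition 4.2. Then $t_\delta=U_MW$, and this word presents the kernel of $\pi_1\Sigma_{h+4}^1\to\Gamma$. It defines the required pencil. ∎

## 5. Proof of Theorem B

We use the following known results.

- A nontrivial Lefschetz fibration has a nonseparating vanishing cycle [Sm1].
- Every section of a nontrivial Lefschetz fibration has negative square [Sm2, St].
- On a closed surface of genus at least $3$, any two homologous nonseparating curves are joined by a sequence of homologous curves in which consecutive curves are disjoint [Pu].

Since $H_1(\Gamma)=\mathbb Z^{2h}$, we have $s(\Gamma)=h$. A genus-$h$ fibration with group $\Gamma$ would have only separating vanishing cycles, so it would be trivial. Then $\Gamma\cong\pi$, which is impossible because $\pi$ is Hopfian.

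By Theorem A, it remains to exclude a fibration $X$ of genus $h+1$ with a section and with $\pi_1X=\Gamma$. Suppose that one exists, and let $F$ be a regular fiber. It is nontrivial, since $b_1(X)<b_1(F)$. We will compute its canonical class $K$. We identify $H_2(X;\mathbb Q)$ with $H^2(X;\mathbb Q)$.

**Step 1: cup products.** There is a standard exact sequence
$$H_2(X)\to\Lambda^2H_1(X)\to[\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]]\to0,$$
whose first map is dual to the cup product. By the hypothesis on $R$, the second map is the same for $\Gamma$ as for $\pi$. Its kernel is therefore generated by the image of $[\Sigma_h]$.

Let $\omega$ be the unimodular intersection form on $H^1(\Sigma_h)=H^1(X)$. It follows that for each $z\in H_2(X)$ there is an integer $n(z)$ with
$$(\alpha\cup\beta)(z)=n(z)\,\omega(\alpha,\beta)\qquad\text{for all }\alpha,\beta\in H^1(X). \tag{2}$$

The lattice $H^1(X)$ is a direct summand of $H^1(F)$. If a prime divided $n(F)$, reduction modulo that prime would give an isotropic subspace of dimension $2h$ in a symplectic space of dimension $2h+2$. This is impossible for $h\ge2$. So $n(F)=\pm1$.

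Consequently $H_1(F)=E\oplus E^\perp$, where $E=\ker(H_1F\to H_1X)$ is unimodular of rank $2$. The class of every vanishing cycle lies in $E$. Choose a one-holed torus $T\subset F$ with $H_1(T)=E$.

Let $\alpha_1,\beta_1,\dots,\alpha_h,\beta_h$ be a basis of $H^1(X)$ that is symplectic on $F$, and put $\Theta=\sum\alpha_i\cup\beta_i$. By (2), $\Theta=h\,\alpha_1\cup\beta_1$ rationally. Hence
$$\Theta\cdot F=h,\qquad\Theta^2=0 .$$

Let there be $n_0$ irreducible and $n_1$ reducible singular fibers. By (2), a fiber component $C$ with $n(C)\ne0$ has genus at least $h$. Each reducible fiber has such a component, since $n(F)\neq 0$. By relative minimality the other component is a torus, and $n$ vanishes on it because $h\geq 2$. Call these tori $C_1,\dots,C_{n_1}$. They satisfy
$$C_j^2=-1,\qquad K\cdot C_j=1,\qquad\Theta\cdot C_j=0 .$$

**Step 2: the class $\kappa=K-2\Theta+\sum C_j$ is a rational multiple of $F$.** Let $X^\circ$ be the complement of a neighborhood of a regular fiber. By the exact sequence of the pair $(X,X^\circ)$, it suffices to show that $\kappa$ vanishes on $H_2(X^\circ)$.

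Join each nonseparating vanishing cycle to the homologous curve in $T$ by a sequence as in [Pu]. Attach a further Lefschetz handle to $X^\circ$ along each new curve in these sequences. This gives a Lefschetz fibration $X'\supset X^\circ$ over a disk. The canonical class and the duals of the $C_j$ extend to $X'$. So do the $\alpha_i$ and $\beta_i$, since the new curves have classes in $E$. Thus $\kappa$ extends to $X'$.

The space $X'$ is homotopy equivalent to $F$ with one disk attached along each vanishing cycle. We claim that $H_2(X')$ is generated by:

- (a) the classes $F$ and $C_j$;
- (b) the closed surfaces $\widehat S$ obtained by capping, with two of the disks, a subsurface $S\subset F$ bounded by consecutive curves of a sequence;
- (c) the classes supported on $T$ and the disks attached to the final curves of the sequences.

Indeed, given a cycle, we use the $C_j$ to remove the disks on separating curves. We then use the surfaces $\widehat S$ to move the coefficients of the remaining disks along the sequences into $T$. Since $H_1(T)\to H_1(F)$ is injective, what is left is a class of type (c) plus a multiple of $F$.

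On type (a), $\kappa$ vanishes by Step 1 and $K\cdot F=2h$. Classes of types (b) and (c) have representatives that avoid the reducible fibers, so they pair trivially with each $C_j$.

For type (b), let $S$ have genus $i$, and let $v\in E$ be the class of its boundary curves. These two disjoint vanishing cycles can be collapsed in the same fiber. There $\widehat S$ becomes a component of square $-2$, so adjunction gives $K\cdot\widehat S=2i$.

The image of $H_1(S)$ lies in $v^\perp=\mathbb Zv\oplus E^\perp$, and on this subgroup the projection to $E^\perp$ preserves the intersection form. Now $\Theta\cdot\widehat S$ is the sum of the intersection numbers of the projections of $i$ standard symplectic pairs of $S$. So $\Theta\cdot\widehat S=i$, and $\kappa\cdot\widehat S=0$.

For type (c), the $\alpha_i$ and $\beta_i$ vanish on $T$, so $\Theta$ vanishes. Also $K$ vanishes, because $T$ has a framing in which all nonseparating curves have winding number zero. This proves the claim of Step 2, and we may write
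$$K=2\Theta-\sum C_j+\mu F,\qquad\mu\in\mathbb Q. \tag{3}$$

**Step 3: $\mu=-2$.** Squaring (3) gives $K^2=4h\mu-n_1$.

We compute $K^2$ a second way. A neighborhood of an irreducible singular fiber has signature $0$, and a neighborhood of a reducible one has signature $-1$. By Meyer [Me], the signature of the remaining surface bundle is determined by the local system $H_1(F)$ and is additive under orthogonal sums.

The summand $E^\perp$ is constant and contributes $0$. The summand $E$ is the local system of a genus-one Lefschetz fibration with $n_0$ singular fibers, so it contributes $-2n_0/3$. The signature and Euler characteristic of $X$ are therefore
$$\operatorname{sign}X=-\tfrac23n_0-n_1,\qquad e(X)=-4h+n_0+n_1 .$$
Hence $K^2=2e(X)+3\operatorname{sign}X=-8h-n_1$, and $\mu=-2$.

**Step 4: the contradiction.** Let $\sigma$ be a section. It is a sphere, so $\Theta\cdot\sigma=0$. Also $C_j\cdot\sigma\ge0$. By (3), $K\cdot\sigma\le-2$. Adjunction gives $K\cdot\sigma=-2-\sigma^2$, so $\sigma^2\ge0$. But sections have negative square. ∎

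## 6. Proof of Theorem C

Let $\Sigma=\Sigma_g^b$ with $g\ge3$ and $1\le b\le3$, and fix $N$. Call $x\in G_N$ *bounded* if $\tau^k\succeq x$ and $\tau^k\succeq x^{-1}$ for some $k\ge0$. Since $\tau$ is central, the bounded elements form a normal subgroup $B$ of $G_N$.

**Lemma 6.1.**

1. *If $Y\subset\Sigma$ is a null subsurface of genus at least $2$, then $\mathrm{Mod}(Y)\subset B$.*
2. *Let $\gamma_0,\gamma_1,\gamma_2$ be disjoint curves. Suppose that $\gamma_0\cup\gamma_1$ and $\gamma_1\cup\gamma_2$ bound two-holed tori with disjoint interiors, containing null one-holed tori $T$ and $T'$ respectively. Then $u=t_{\gamma_0}t_{\gamma_1}^{-1}$ and $u'=t_{\gamma_1}t_{\gamma_2}^{-1}$ lie in $G_N$ and are equal in $G_N/B$.*

*Proof.* (1) The surface $Y$ contains two disjoint one-holed tori. By Proposition 4.1(1), the twist about a nonseparating curve in one of them is bounded. Since $Y$ has genus at least $2$, the group $\mathrm{Mod}(Y)\subset G_N$ is generated by the conjugates of this twist [FM].

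(2) Both $u$ and $u'$ become trivial when $T$ and $T'$ are replaced by disks, so they preserve $N$. Let $Y$ be a neighborhood of $T$, $T'$ and an arc that joins them inside the two-holed tori and crosses $\gamma_1$ once. Then $Y$ is null and has genus $2$.

The curves $\gamma_0,\gamma_2,\partial T,\partial T'$ bound a four-holed sphere. Its lantern relation is
$$t_{\gamma_0}t_{\gamma_2}t_{\partial T}t_{\partial T'}=t_{f(\gamma_1)}\,t_{\gamma_1}\,t_{\partial Y},$$
where $f\in\mathrm{Mod}(Y)$ is a half twist, of the appropriate sign, exchanging $T$ and $T'$. Therefore
$${}^fu=t_{f(\gamma_1)}^{-1}t_{\gamma_0}=u'\,t_{\partial Y}t_{\partial T}^{-1}t_{\partial T'}^{-1}.$$
By part 1, $f$ and the last three factors lie in $B$. ∎

*Proof of Theorem C.* Suppose that $F=mA$ modulo torsion. Then $A^2=0$, so $K\cdot A$ is even. Since $K\cdot F=2g-2$, it follows that $m$ divides $g-1$.

Conversely, let $m$ divide $g-1$. If $g=2$, then $m=1$, and any simply connected genus-$2$ fibration with a section will do. So assume $g\ge3$.

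On $\Sigma=\Sigma_g^1$, choose disjoint curves $\gamma_0,\dots,\gamma_{g-1}$ as follows. Consecutive curves bound two-holed tori $E_1,\dots,E_{g-1}$, and $\gamma_{g-1},\gamma_0,\partial\Sigma$ bound a pair of pants. Let $\beta$ be a curve meeting each $\gamma_i$ once.

Let $N$ be the kernel of the map $\pi_1\Sigma\to\mathbb Z/m$ given by algebraic intersection with $\beta$. The complement $Y$ of a neighborhood of $\beta$ is null and has genus $g-1\ge2$. So $\mathrm{Mod}(Y)\subset B$. Each $E_i\cap Y$ is a null one-holed torus.

Put $u_i=t_{\gamma_{i-1}}t_{\gamma_i}^{-1}$. By Lemma 6.1(2), all the $u_i$ are equal in $G_N/B$.

The curves $\gamma_0$ and $\gamma_1$ each meet $Y$ in one arc joining the two copies of $\beta$. By change of coordinates, some $f\in\mathrm{Mod}(Y)$ has $f(\gamma_0)=\gamma_1$. The element $t_{\gamma_0}^m$ acts trivially on $H_1(\Sigma;\mathbb Z/m)$, so it lies in $G_N$. Since $B$ is normal in $G_N$,
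$$u_1^m=t_{\gamma_0}^m\,f\,t_{\gamma_0}^{-m}\,f^{-1}\in B .$$
As $m$ divides $g-1$, we conclude that
$$u=u_1\cdots u_{g-1}=t_{\gamma_0}t_{\gamma_{g-1}}^{-1}\in B.$$

Let $w$ be the product of the twists about the following curves: a pair of generators of each torus $E_i\cap Y$, the curve $\beta$, and the curve $t_{\gamma_0}^m(\beta)$. All these twists are bounded. Killing the tori and the boundary leaves $\mathbb Z\gamma_0\oplus\mathbb Z\beta$, so $w$ presents $N$.

Since $wu^{-1}\in B$, we have $\tau^k\succeq wu^{-1}$ for some $k$. Thus
$$\tau^ku=w'w$$
for a positive word $w'$ in nonseparating null curves.

Cap $\partial\Sigma$ with a marked disk. The left side becomes the point-push along $\gamma_0^{\pm1}$, which is trivial once the marked point is forgotten. So $w'w$ defines a Lefschetz fibration $X\to S^2$. The complement $X^\circ$ of a neighborhood of a regular fiber has fundamental group $\pi_1\Sigma/N=\mathbb Z/m$, generated by $\gamma_0$.

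The marked point gives a section of $X^\circ\to D^2$. Because the total monodromy is the point-push, the boundary of this section in $\partial X^\circ=F\times S^1$ is the product of $\gamma_0^{\pm1}$ and a meridian of $F$. So the meridian generates $\pi_1X^\circ$, and $X$ is simply connected.

Finally, in the exact sequence
$$H_2(X)\xrightarrow{\ \cdot F\ }H_2(X,X^\circ)=\mathbb Z\longrightarrow H_1(X^\circ)=\mathbb Z/m,$$
the second map sends $1$ to the meridian. Hence the first map has image $m\mathbb Z$. By Poincaré duality, $F$ has divisibility $m$. ∎

## 7. Proof of Theorem D

We use two known facts.

- No algorithm decides whether a finite presentation $\Gamma=\langle x,y\mid r_1,\dots,r_k\rangle$ defines the trivial group. This is the two-generator form of the Adian–Rabin theorem [Mi, §3].
- If a word $W$ in Dehn twists has central product, and $\phi$ lies in the group generated by its letters, then $W$ and ${}^\phi W$ are Hurwitz equivalent [Au1, §2].

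**The surface.** Let $Q$ be a pair of pants with an interior base point. Choose arcs from the base point to two of the boundary circles, disjoint except at the base point. Let $x,y$ be the corresponding free generators of $\pi_1Q$.

Form the double $Q^+\cup Q^-$, and join the two base points by a tube with meridian $a$. Away from the arcs, insert a one-holed torus $T_2$ in $Q^+$. Likewise insert $g-4\ge1$ one-holed tori and three holes in $Q^-$, and let $T_3$ be one of these tori. The result is $\Sigma\cong\Sigma_g^3$.

Collapsing the tube, the tori and the holes, and folding onto $Q$, gives a surjection $\pi_1\Sigma\to\pi_1Q\to\Gamma$. Let $N$ be its kernel. The two doubled arcs close up over the tube to null curves $b_x$ and $b_y$, each meeting $a$ once. A neighborhood $T_1$ of $a\cup b_x$ is a null one-holed torus disjoint from $T_2$.

Let $\widehat Q$ be $Q^+$ with $T_2$ inserted. Its fundamental group is free on $x,y,a_2,b_2$, where $a_2,b_2$ come from $T_2$. For $v\in\pi_1\widehat Q$, let $\phi_v$ be the slide along $v$ of the foot of the tube in $Q^+$. If $f$ is supported in $\widehat Q$ away from that foot, then ${}^f\phi_v=\phi_{f(v)}$ up to powers of $t_a$.

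**Some bounded elements.**

(i) The elements $t_a$, $\phi_{a_2}$ and $\phi_{b_2}$ are supported in a null genus-$2$ neighborhood of $T_1$, $T_2$ and a connecting arc. They are bounded by Lemma 6.1(1).

(ii) Regard $T_2$ as a tube with meridian $a_2$, and let $f_j$ slide one of its feet along $r_j$ inside $\widehat Q$. Then $f_j\in G_N$. Put $v_j=f_j(b_2)$. The element $\phi_{v_j}={}^{f_j}\phi_{b_2}$ is bounded. The image of $v_j$ in $\pi_1Q$ is conjugate to $r_j^{\pm1}$.

(iii) Let $w\in\{x,y\}$. A neighborhood of the union of $a$, $b_w$ and the boundary circle of $Q$ corresponding to $w$ is a two-holed torus. Its boundary curves are $\gamma_0\subset Q^+$ and $\gamma_1\subset Q^-$. Let $\gamma_2\subset Q^-$ be a band sum of $\gamma_1$ with $\partial T_3$.

By Lemma 6.1(2), $\psi_w=t_{\gamma_0}t_{\gamma_1}^{-2}t_{\gamma_2}$ is bounded. The twists $t_{\gamma_1}$ and $t_{\gamma_2}$ commute with every $\phi_v$. In $\widehat Q$, the curve $\gamma_0$ cuts off a boundary collar that contains the base point and has core $w$. So $t_{\gamma_0}$ acts on $\pi_1\widehat Q$ as conjugation by $w^{\pm1}$. Hence, up to powers of $t_a$,
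$${}^{\psi_w}\phi_v=\phi_{w^{\pm1}vw^{\mp1}}.$$

Let $H\subset B$ be generated by the finite set $\{t_a,\phi_{a_2},\phi_{b_2},\phi_{v_1},\dots,\phi_{v_k},\psi_x,\psi_y\}$. The set $\{v:\phi_v\in H\}$ is a subgroup of $\pi_1\widehat Q$. It contains $a_2$, $b_2$ and the $v_j$, and it is normalized by $x$ and $y$. It is therefore normal, and the quotient by it is a quotient of $\Gamma$. In particular,
$$\Gamma=1\quad\Longrightarrow\quad\phi_x,\phi_y\in H. \tag{4}$$

**The factorizations.** For each generator $\eta$ of $H$, there is a $k$ such that $\tau^k\eta$ and $\tau^k\eta^{-1}$ are both positive words in nonseparating null curves. Append these pairs of words to a word given by Proposition 4.1(2). We obtain a positive word $W$ in nonseparating twists with three properties:

- its product is some $\tau^M$;
- it presents $N$;
- its letters, together with $\tau$, generate a group containing $H$.

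Such a word can be computed from the presentation of $\Gamma$. The generators of $H$ are explicit, and so is a finite normal generating set of $N$. The word problem in $\mathrm{Mod}(\Sigma)$ is solvable. So each of the three properties, when true, has a finite certificate that can be checked. An exhaustive search over words and certificates therefore terminates.

Now compare the following two factorizations of $\tau^{3M}$:
$$W_1=W\cdot W\cdot W,\qquad W_2=W\cdot{}^{\phi_x}W\cdot{}^{\phi_y}W .$$
The total space of $W_1$ has fundamental group $\Gamma$. The total space of $W_2$ is simply connected, because $\phi_x(b_x)\in\phi_x(N)$ and $\phi_y(b_y)\in\phi_y(N)$ map to conjugates of $x^{\pm1}$ and $y^{\pm1}$ in $\Gamma$.

If $\Gamma\ne1$, the two total spaces are not even homotopy equivalent. If $\Gamma=1$, then $W_1$ and $W_2$ are Hurwitz equivalent, by (4), the second quoted fact and the centrality of $\tau$. Cap the boundary to obtain factorizations of $1\in\mathrm{Mod}(\Sigma_g)$. An algorithm for any of the problems in Theorem D would then decide whether $\Gamma$ is trivial.

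For pencils, identify $\Sigma$ with the subsurface $Z\subset\Sigma_{g+2}^1$ of Proposition 4.2, taking the present $T_1,T_2$ to the two distinguished tori of $Z$. The words $U_{3M}W_1$ and $U_{3M}W_2$ are factorizations of $t_\delta$. They define pencils of genus $g+2$ with fundamental groups $\Gamma$ and $1$ respectively, and they are Hurwitz equivalent when $\Gamma=1$. The same conclusion follows. ∎

## References

- [ABKP] J. Amorós, F. Bogomolov, L. Katzarkov, T. Pantev, *Symplectic Lefschetz fibrations with arbitrary fundamental groups*, J. Differential Geom. 54 (2000).
- [AC] T. Altunöz, A. Çengel, *Low-slope Lefschetz fibrations with finitely presented fundamental groups*, arXiv:2611.28258.
- [Au1] D. Auroux, *A stable classification of Lefschetz fibrations*, Geom. Topol. 9 (2005).
- [Au2] D. Auroux, *Mapping class group factorizations and symplectic 4-manifolds: some open problems*, Proc. Sympos. Pure Math. 74 (2006).
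- [Ba] R. İ. Baykur, *Small symplectic Calabi–Yau surfaces and exotic 4-manifolds via genus-3 pencils*, arXiv:1511.05951 (2015).
- [BH] R. İ. Baykur, N. Hamada, *Sections, pseudosections, and multisections of Lefschetz fibrations*, arXiv:2610.01776.
- [BKM] R. İ. Baykur, M. Korkmaz, N. Monden, *Sections of surface bundles and Lefschetz fibrations*, Trans. Amer. Math. Soc. 365 (2013).
- [BMV] R. İ. Baykur, N. Monden, J. Van Horn-Morris, *Positive factorizations of mapping classes*, Algebr. Geom. Topol. 17 (2017).
- [BV] R. İ. Baykur, J. Van Horn-Morris, *Topological complexity of symplectic 4-manifolds and Stein fillings*, J. Symplectic Geom. 14 (2016).
- [DKP] E. Dalyan, M. Korkmaz, M. Pamuk, *Arbitrarily long factorizations in mapping class groups*, Int. Math. Res. Not. (2015).
- [Do] S. K. Donaldson, *Lefschetz pencils on symplectic manifolds*, J. Differential Geom. 53 (1999).
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton Univ. Press, 2012.
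- [Go] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).
- [GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.
- [Kn] S. Knavel, *A note on the topology of Lefschetz fibrations*, arXiv:2510.03173.
- [Kob] R. Kobayashi, *On genera of Lefschetz fibrations and finitely presented groups*, arXiv:1403.7736.
- [KM] R. Kobayashi, N. Monden, *Lefschetz pencils and finitely presented groups*, arXiv:1404.5380.
- [Kor] M. Korkmaz, *Lefschetz fibrations and an invariant of finitely presented groups*, Int. Math. Res. Not. (2009).
- [LT] E. Liberman, M. Teicher, *The Hurwitz equivalence problem is undecidable*, arXiv:math/0511153.
- [Me] W. Meyer, *Die Signatur von Flächenbündeln*, Math. Ann. 201 (1973).
- [Mi] C. F. Miller III, *Decision problems for groups: survey and reflections*, MSRI Publ. 23 (1992).
- [Pu] A. Putman, *A note on the connectivity of certain complexes associated to surfaces*, Enseign. Math. 54 (2008).
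- [Sm1] I. Smith, *Lefschetz fibrations and the Hodge bundle*, Geom. Topol. 3 (1999).
- [Sm2] I. Smith, *Geometric monodromy and the hyperbolic disc*, Q. J. Math. 52 (2001).
- [Sm3] I. Smith, *Torus fibrations on symplectic four-manifolds*, Turkish J. Math. 25 (2001).
- [St] A. Stipsicz, *Indecomposability of certain Lefschetz fibrations*, Proc. Amer. Math. Soc. 129 (2001).
- [Xi] G. Xiao, *Irregularity of surfaces with a linear pencil*, Duke Math. J. 55 (1987).
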